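\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{\sc Theorem}[section]
\newtheorem{proposition}[theorem]{\sc Proposition}
\newtheorem{lemma}[theorem]{\sc Lemma}
\newtheorem{corollary}[theorem]{\sc Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{\sc Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{\sc Remark}
\newcommand{\ot}{\otimes}
\newcommand{\id}{\mathrm{Id}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\rr}{\overline{\operatorname{rk}}\,}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\VecG}{\mathsf{Vec}_{G}}

\title{On the Hanna Neumann inequality for free Lie algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Using Newman's correspondence between Hopf subalgebras and quotient module coalgebras, we prove the analogue of the Hanna Neumann conjecture for free Lie algebras over any field: two nonzero subalgebras of finite ranks $h$ and $k$ intersect in a subalgebra of rank at most $(h-1)(k-1)+1$. Rank at least $(h-1)(k-1)$ occurs for all $h$ and $k$. The inequality also holds for free restricted Lie algebras and for free color Lie superalgebras. As a further application of the method, we obtain Mineyev's submultiplicativity of $\ell^2$-cycles, in all dimensions, for every countable locally indicable group.
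\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Free Lie algebras share many properties with free groups. Their subalgebras are free, by theorems of A.~I.~Shirshov \cite{Shirshov} and E.~Witt \cite{Witt}, so each subalgebra has a rank. The intersection of two finitely generated subalgebras is finitely generated. This was proven by G.~P.~Kukin \cite{Kukin} (see \cite{BMPZ,MZ} for the theory of free color Lie superalgebras), and it is the counterpart of Howson's theorem for free groups \cite{Howson}.

For groups, much more is known. Write $\rr=\max(\rk-1,0)$ for the reduced rank. H.~Neumann \cite{Neumann} conjectured that finitely generated subgroups of a free group satisfy
\begin{equation}\label{eq:HN}
\rr(H\cap K)\leq \rr(H)\cdot\rr(K),
\end{equation}
and she proved this up to a factor $2$. The conjecture was settled more than fifty years later by J.~Friedman \cite{Friedman} and I.~Mineyev \cite{Mineyev}. Its analogues were then established for free pro-$p$ groups \cite{Jaikin}, Demushkin groups \cite{JS} and surface groups \cite{AJ}. These proofs use actions on graphs or subgroups of finite index, and neither is available for Lie algebras in characteristic zero. To our knowledge, \eqref{eq:HN} has remained open for free Lie algebras, and we know of no earlier bound for them which depends only on the two ranks.

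In this paper, we prove \eqref{eq:HN} for free Lie algebras over any field, for free restricted Lie algebras, and for free color Lie superalgebras. Our starting point is the method by which A.~Sciandra and Z.~Zuo \cite{SZ} obtain the regularity of the category of cocommutative Hopf monoids. They control pullbacks by passing, through a categorical form of Newman's Theorem \cite{Newman}, from Hopf subobjects to quotient module coalgebras. An intersection is a pullback, and the same passage shows that, for Hopf subalgebras $B,C$ of a cocommutative Hopf algebra $A$, the comultiplication induces an injective map of $A$-modules
\begin{equation}\label{eq:embedding}
A/A(B\cap C)^{+}\longrightarrow A/AB^{+}\ot A/AC^{+}.
\end{equation}
When $A$ is a free algebra, reduced ranks are dimensions of spaces $\mathrm{Tor}_1^A(D,-)$, where $D$ is a division ring containing $A$. So it remains to bound $\mathrm{Tor}_1$ of a tensor product.

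For groups, this homological formulation is due to A.~Jaikin-Zapirain \cite{Jaikin}, and it is close to those in \cite{Friedman,Mineyev}. From Y.~Antol\'in and A.~Jaikin-Zapirain \cite{AJ} we take the idea of extending scalars to a field with a nontrivial action, in order to find a submodule of small codimension on which $\mathrm{Tor}_1$ vanishes. They obtain this submodule from a Hall property for subgroups of finite index. We obtain it by adjoining generic linear functionals, which can be done for every module. \medskip

\noindent The paper is arranged in the following way. Section \ref{sec:prelim} collects what we need about Hopf algebras and free ideal rings. In Section \ref{sec:newman}, we deduce \eqref{eq:embedding} from Newman's Theorem (Proposition \ref{prop:wedge}). In Section \ref{sec:generic}, we construct the generic functionals (Lemma \ref{lem:generic}) and bound $\mathrm{Tor}_1$ of a tensor product of graded modules (Proposition \ref{prop:graded}). In Section \ref{sec:main}, we remove the grading (Theorem \ref{thm:ideals}) and obtain \eqref{eq:HN} for Hopf subalgebras (Corollary \ref{cor:hopf}) and for Lie subalgebras (Theorem \ref{thm:main}). The bound is within $1$ of the optimum for all ranks (Proposition \ref{prop:sharp}), and it is attained in the restricted and super cases (Remark \ref{rmk:equality}). In Section \ref{sec:groups}, we apply generic functionals to the submultiplicativity question of \cite{Mineyev} (Theorem \ref{thm:leafages}). \medskip

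\noindent\textit{Notations and conventions}. We work over a field $\Bbbk$, and $\ot$ means $\ot_{\Bbbk}$. We fix a finitely generated abelian group $G$ and a bicharacter $\chi:G\times G\to\Bbbk^{\times}$ with $\chi(g,h)\chi(h,g)=1$. If $G$ is nontrivial, we assume $\mathrm{char}(\Bbbk)\neq2$. For homogeneous vectors $v,w$, we write $\chi(v,w)$ for the value of $\chi$ on their degrees. The category $\VecG$ of $G$-graded vector spaces has the symmetry $v\ot w\mapsto\chi(v,w)w\ot v$. For ordinary and restricted Lie algebras one takes $G$ trivial, and then all factors $\chi$ may be ignored. The kernel of the counit of a Hopf algebra $B$ is denoted by $B^{+}$. Modules are left modules unless we say otherwise.

\section{Preliminaries}\label{sec:prelim}

Let $A$ be a cocommutative Hopf algebra in $\VecG$. Its Hopf subalgebras and quotients are understood to be $G$-graded. For a surjective morphism $\pi:A\to Q$ of $A$-module coalgebras, set
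\[
A^{\mathrm{co}Q}:=\{a\in A\mid(\pi\ot\id)\Delta(a)=\pi(1)\ot a\}.
\]

\begin{theorem}[Newman's correspondence]\label{thm:newman}
The assignments $B\mapsto A/AB^{+}$ and $Q\mapsto A^{\mathrm{co}Q}$ are mutually inverse bijections between the Hopf subalgebras of $A$ and its quotient $A$-module coalgebras.
\end{theorem}

This is \cite[Theorem 4.1]{Newman} for $G$ trivial, \cite[Theorem 3.10]{Masuoka} for super vector spaces, and \cite[Theorem 5.20]{Sciandra} in general. The common categorical form is \cite[Theorem 5.4]{SZ}. \medskip

A \textit{fir} is a ring whose left and right ideals are free of unique rank. An $n\times n$ matrix is \textit{full} if it is not the product of an $n\times(n-1)$ matrix and an $(n-1)\times n$ matrix. We use the following results of P.~M.~Cohn, see \cite[\S5.3]{CohnSF} and \cite[Chapter 2 and \S7.5]{CohnFIR}.

\begin{theorem}\label{thm:cohn}
The following statements hold:
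\begin{itemize}
\item[1)] Free associative $\Bbbk$-algebras are firs. So are the skew polynomial rings $F[x;\sigma,\delta]$, where $F$ is a division ring, $\sigma$ is an automorphism and $\delta$ is a $\sigma$-derivation.
\item[2)] The ring coproduct, over a division ring $F$, of firs containing $F$ is a fir.
\item[3)] Every fir $R$ embeds in a division ring, its universal field of fractions, which is the universal localization of $R$ at the set of full matrices.
\end{itemize}
\end{theorem}

Let now $X$ be a finite set whose elements have degrees in $G$. The free algebra $A=\Bbbk\langle X\rangle$ is a cocommutative Hopf algebra in $\VecG$, with the elements of $X$ primitive. It acts on the tensor product of two $G$-graded modules by
\begin{equation}\label{eq:tensor}
x(n\ot m)=xn\ot m+\chi(x,n)\,n\ot xm\qquad(x\in X).
\end{equation}
The algebra $A$ is also graded by word length. We call a module $M$ \textit{$\mathbb{N}$-graded} if $M=\bigoplus_{i\geq0}M_i$ and $xM_i\subseteq M_{i+1}$ for all $x\in X$. For a left ideal $J$, let $\gr J$ be the span of the components of highest length of its elements. If $A/J$ is filtered by the images of the spaces $A_{\leq i}$, then $\gr(A/J)=A/\gr J$.

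\begin{lemma}\label{lem:grrank}
For every left ideal $J$ of $\Bbbk\langle X\rangle$, we have $\rk(\gr J)=\rk(J)$.
\end{lemma}

\begin{proof}
The ideal $\gr J$ is a projective $\mathbb{N}$-graded module over a connected graded algebra, so it has a homogeneous basis. Lift this basis to $J$. The lifts generate $J$, by induction on the length. They are independent over $A$, since the highest component of a relation between them would be a relation between the basis elements.
\end{proof}

For a right $A$-module $E$ and a left $A$-module $P$, define
\[
\partial:(E\ot P)^{X}\to E\ot P,\qquad \partial\big((e\ot p)_x\big)=ex\ot p-e\ot xp,
\]
where $(-)_x$ denotes an element placed in the component $x$. We set
\[
Z(E,P):=\mathrm{Ker}(\partial).
\]
The bimodule resolution $0\to A\ot\Bbbk X\ot A\to A\ot A\to A\to0$ shows that $Z(E,P)=\mathrm{Tor}_1^A(E,P)$ and $\mathrm{Coker}(\partial)=E\ot_AP$. For submodules $E'\subseteq E$ and $P'\subseteq P$, the definition gives
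\begin{equation}\label{eq:sub}
Z(E',P')=Z(E,P)\cap(E'\ot P')^{X}.
\end{equation}

\begin{lemma}\label{lem:rank}
Let $A=\Bbbk\langle X\rangle\to D$ be any injective algebra map into a division $\Bbbk$-algebra. Then $\dim_DZ(D,A/J)=\rr(J)$ for every left ideal $J$, of finite or infinite rank.
\end{lemma}

\begin{proof}
This is clear for $J=0$. Otherwise, consider the exact sequence $0\to Z(D,A/J)\to D\ot_AJ\to D$ of left $D$-spaces. The middle term has dimension $\rk(J)$, and the last map is nonzero, hence surjective.
\end{proof}

\section{Intersections and Newman's Theorem}\label{sec:newman}

In this section, $A$ is any cocommutative Hopf algebra in $\VecG$. We identify the operation on left ideals which corresponds to the intersection of Hopf subalgebras.

\begin{definition}
Let $I,J$ be $G$-graded left ideals of $A$, with projections $\pi_I:A\to A/I$ and $\pi_J:A\to A/J$. Their \textit{wedge} $I\wedge J$ is the kernel of
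\[
(\pi_I\ot\pi_J)\Delta:A\to A/I\ot A/J.
\]
\end{definition}

This map sends $a$ to $a\cdot(\pi_I(1)\ot\pi_J(1))$. Hence $I\wedge J$ is a left ideal, and $A/(I\wedge J)$ is a submodule of $A/I\ot A/J$.

\begin{proposition}\label{prop:wedge}
For Hopf subalgebras $B,C$ of $A$, we have
\[
AB^{+}\wedge AC^{+}=A(B\cap C)^{+}.
\]
\end{proposition}

\begin{proof}
Put $I:=AB^{+}$, $J:=AC^{+}$ and $f:=(\pi_I\ot\pi_J)\Delta$. Since $A$ is cocommutative, $\Delta$ is a morphism of coalgebras. Thus $f$ is a morphism of $A$-module coalgebras, and its image $Q$ is a quotient $A$-module coalgebra of $A$. By Theorem \ref{thm:newman}, we have $\mathrm{Ker}(f)=A(A^{\mathrm{co}Q})^{+}$. It remains to prove that $A^{\mathrm{co}Q}=B\cap C$.

Let $a\in A^{\mathrm{co}Q}$, so that $(f\ot\id)\Delta(a)=\pi_I(1)\ot\pi_J(1)\ot a$. Applying the counit of $A/J$, we get $(\pi_I\ot\id)\Delta(a)=\pi_I(1)\ot a$. Hence $a\in B$, by Theorem \ref{thm:newman}. In the same way, $a\in C$.

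Conversely, $B\cap C$ is a subcoalgebra, on which $\pi_I=\varepsilon(-)\pi_I(1)$ and $\pi_J=\varepsilon(-)\pi_J(1)$. Therefore $f=\varepsilon(-)f(1)$ on $B\cap C$, and this gives $B\cap C\subseteq A^{\mathrm{co}Q}$.
\end{proof}

\section{Generic functionals and tensor products}\label{sec:generic}

In this section and the next, $A=\Bbbk\langle X\rangle$. Our aim here is to bound the dimension of $Z(D,N\ot M)$ for a suitable division ring $D$. We begin by moving $N$ to the first variable.

Let $D$ be a division $\Bbbk$-algebra containing $A$, and let $N$ be a $G$-graded $A$-module. Since $A$ is free, the formula
\begin{equation}\label{eq:right}
(d\ot n)\cdot x:=\chi(x,n)^{-1}(dx\ot n-d\ot xn),
\end{equation}
for $x\in X$ and $n$ homogeneous, makes $D\ot N$ a right $A$-module. This action commutes with left multiplication by $D$.

\begin{lemma}\label{lem:switch}
For every $G$-graded $A$-module $M$, there is an isomorphism of left $D$-spaces $Z(D\ot N,M)\cong Z(D,N\ot M)$. In particular, $Z(D\ot N,\Bbbk)\cong Z(D,N)$, where $X$ acts on $\Bbbk$ by zero.
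\end{lemma}

\begin{proof}
Let $\theta$ be the automorphism of $(D\ot N\ot M)^X$ which multiplies $(d\ot n\ot m)_x$ by $\chi(x,n)^{-1}$. By \eqref{eq:tensor}, the map $\partial$ of the pair $(D,N\ot M)$ sends $\theta((d\ot n\ot m)_x)$ to
\[
\chi(x,n)^{-1}(dx\ot n-d\ot xn)\ot m-d\ot n\ot xm.
\]
By \eqref{eq:right}, this is the image of $(d\ot n\ot m)_x$ under the map $\partial$ of the pair $(D\ot N,M)$. So $\theta$ identifies the two kernels.
\end{proof}

Next, we choose $D$ so that $D\ot N$ has many bimodule maps to $D$.

\begin{lemma}\label{lem:generic}
Let $N$ be a $G$-graded $A$-module. There are a division $\Bbbk$-algebra $D\supseteq A$ and maps $\mu_l:D\ot N\to D$, for $l\geq1$, which are left $D$-linear and right $A$-linear and satisfy $\bigcap_l\mathrm{Ker}(\mu_l)=0$.
\end{lemma}

\begin{proof}
Let $W$ be the direct sum of countably many copies of $N$, with inclusions $g_l:N\to W$ for $l\geq1$. Let $T$ be the tensor algebra of $W$, and let $F$ be its universal field of fractions.

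For $x\in X$, consider the algebra map from $T$ to the upper triangular $2\times2$ matrices over $F$ given, for $n$ homogeneous, by
\[
g_l(n)\longmapsto\begin{pmatrix}\chi(x,n)g_l(n)&g_l(xn)\\0&g_l(n)\end{pmatrix}.
\]
Its diagonal entries are automorphisms of $T$. Hence it sends a full matrix over $T$ to a block triangular matrix whose diagonal blocks are full, and so invertible over $F$. By 3) of Theorem \ref{thm:cohn}, the map extends to $F$. The extension has the form
\[
\lambda\longmapsto\begin{pmatrix}\sigma_x(\lambda)&\delta_x(\lambda)\\0&\lambda\end{pmatrix},
\]
where $\sigma_x$ is a $\Bbbk$-automorphism of $F$ and $\delta_x$ is a $\Bbbk$-linear $\sigma_x$-derivation.

Let $R$ be the coproduct over $F$ of the rings $F[x;\sigma_x,\delta_x]$, $x\in X$, in which $x\lambda=\sigma_x(\lambda)x+\delta_x(\lambda)$. By Theorem \ref{thm:cohn}, $R$ is a fir. Let $D$ be its universal field of fractions. The ring $R$ acts on $F\ot A$, with $F$ acting by left multiplication and
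\[
x(\lambda\ot a)=\sigma_x(\lambda)\ot xa+\delta_x(\lambda)\ot a.
\]
The image in $R$ of an element $a\in A$ sends $1\ot1$ to $1\ot a$. Thus $A\to R$ is injective, and we regard $A$ as a subalgebra of $D$. In $D$ we have
\begin{equation}\label{eq:comm}
x\,g_l(n)=\chi(x,n)\,g_l(n)\,x+g_l(xn).
\end{equation}

Define $\mu_l(d\ot n):=d\,g_l(n)$. This map is left $D$-linear and, by \eqref{eq:right} and \eqref{eq:comm},
\[
\mu_l\big((d\ot n)\cdot x\big)=\chi(x,n)^{-1}d\big(x\,g_l(n)-g_l(xn)\big)=d\,g_l(n)\,x=\mu_l(d\ot n)\,x.
\]
Finally, suppose that $e=\sum_{j=1}^{r}d_j\ot n_j$ is killed by all $\mu_l$, where the $n_j$ are linearly independent. The entries of the matrix $(g_l(n_j))_{1\leq j,l\leq r}$ are linearly independent in $W$. So some algebra map $T\to\Bbbk$ sends this matrix to the identity matrix. It is therefore full, and hence invertible over $F\subseteq D$. Now the equations $\sum_jd_j\,g_l(n_j)=0$ give $d_1=\dots=d_r=0$.
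\end{proof}

The word length grading enters through the following observation.

\begin{lemma}\label{lem:lowest}
Let $E$ be a right $A$-module with $Z(E,\Bbbk)=0$. Then $Z(E,M)=0$ for every $\mathbb{N}$-graded $A$-module $M$.
\end{lemma}

\begin{proof}
Let $0\neq z\in Z(E,M)$, and let $z_i\in(E\ot M_i)^X$ be its nonzero component of lowest degree. The terms $e\ot xm$ of $\partial z$ have degree greater than $i$. So the vanishing of $\partial z$ in degree $i$ says that $z_i\in Z(E,\Bbbk)\ot M_i=0$, a contradiction.
\end{proof}

We can now combine the three lemmas.

\begin{proposition}\label{prop:graded}
Let $N$ and $D$ be as in Lemma \ref{lem:generic}, and let $M$ be a $G$-graded $A$-module which is also $\mathbb{N}$-graded. If $b:=\dim_DZ(D,N)$ is finite, then there is an injective $D$-linear map
\[
Z(D,N\ot M)\longrightarrow Z(D,M)^{b}.
\]
\end{proposition}

\begin{proof}
Put $E:=D\ot N$. By Lemma \ref{lem:switch}, the subspace $Z(E,\Bbbk)$ of $E^X$ has dimension $b$. The $D$-linear maps $E^X\to D^X$ induced by the $\mu_l$ have no common kernel. We can thus choose them one at a time, each lowering the dimension of the common kernel inside $Z(E,\Bbbk)$, until that kernel is zero. This takes $c\leq b$ steps, and it gives a map
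\[
\mu:=(\mu_{l_1},\dots,\mu_{l_c}):E\to D^{c}.
\]
Its kernel $E'$ is a right $A$-submodule of $E$, and $Z(E',\Bbbk)=0$ by \eqref{eq:sub}. Then $Z(E',M)=0$ by Lemma \ref{lem:lowest}.

Again by \eqref{eq:sub}, $Z(E',M)$ is the kernel of the map $Z(E,M)\to Z(D^c,M)=Z(D,M)^c$ induced by $\mu$. This map is therefore injective, and $Z(E,M)\cong Z(D,N\ot M)$ by Lemma \ref{lem:switch}.
\end{proof}

\section{The Hanna Neumann inequality}\label{sec:main}

To treat subalgebras which are not homogeneous, we have to remove the $\mathbb{N}$-grading. Taking highest components does not commute with intersections. For this reason we degenerate the whole tensor product in \eqref{eq:embedding}, and we change the division ring at the same time.

Let $D\supseteq A$ be a division $\Bbbk$-algebra, let $s$ be a central indeterminate, and let $D(s)$ be the division ring of fractions of $D[s]$. We regard $D[s]$ and $D(s)$ as right $A$-modules through the algebra map $x\mapsto sx$, $x\in X$. This map is injective, since it multiplies the component of length $i$ by $s^i$.

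\begin{lemma}\label{lem:degeneration}
Let $P$ be an $A$-module with an exhaustive filtration $0=P_{-1}\subseteq P_0\subseteq P_1\subseteq\cdots$ by subspaces such that $xP_j\subseteq P_{j+1}$ for all $x\in X$. Then
\[
\dim_{D(s)}Z(D(s),P)\leq\dim_DZ(D,\gr P).
\]
\end{lemma}

\begin{proof}
We may assume that $b:=\dim_DZ(D,\gr P)$ is finite. Filter $D[s]\ot P$ by the $D$-subspaces $V_n:=\sum_{i+j\leq n}Ds^i\ot P_j$, and put
\[
Z_n:=Z(D[s],P)\cap V_n^X.
\]
Setting $s=1$ embeds $V_n/V_{n-1}=\bigoplus_{i+j=n}Ds^i\ot\gr_jP$ into $D\ot\gr P$. The map $\partial$ sends $V_n^X$ to $V_{n+1}$. Under these embeddings, it induces the map $\partial$ of the pair $(D,\gr P)$. Hence $Z_n/Z_{n-1}$ embeds into $Z(D,\gr P)$, and $\dim_DZ_n\leq(n+1)b$.

Let $z_1,\dots,z_r\in Z(D(s),P)$ be linearly independent over $D(s)$. After clearing denominators on the left, we may suppose that they lie in some $Z_t$. For $n\geq t$, the elements $s^iz_j$ with $0\leq i\leq n-t$ lie in $Z_n$ and are linearly independent over $D$. Thus $r(n-t+1)\leq(n+1)b$ for all large $n$, and so $r\leq b$.
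\end{proof}

\begin{theorem}\label{thm:ideals}
Let $I,J$ be finitely generated $G$-graded left ideals of $\Bbbk\langle X\rangle$. Then
\[
\rr(I\wedge J)\leq\rr(I)\cdot\rr(J).
\]
\end{theorem}

\begin{proof}
Set $N:=A/\gr I$ and $M:=A/\gr J$. These modules are $G$-graded and $\mathbb{N}$-graded. Choose $D$ for $N$ as in Lemma \ref{lem:generic}. By Lemmas \ref{lem:grrank} and \ref{lem:rank}, the spaces $Z(D,N)$ and $Z(D,M)$ have dimensions $\rr(I)$ and $\rr(J)$.

Give $P:=A/I\ot A/J$ the tensor product filtration. By \eqref{eq:tensor}, it satisfies the hypothesis of Lemma \ref{lem:degeneration}, and $\gr P\cong N\ot M$ as $A$-modules. Since $A/(I\wedge J)$ is a submodule of $P$, we obtain
\begin{align*}
\rr(I\wedge J)&=\dim_{D(s)}Z\big(D(s),A/(I\wedge J)\big)&&\text{by Lemma \ref{lem:rank}}\\
&\leq\dim_{D(s)}Z(D(s),P)&&\text{by \eqref{eq:sub}}\\
&\leq\dim_DZ(D,N\ot M)&&\text{by Lemma \ref{lem:degeneration}}\\
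&\leq\rr(I)\cdot\rr(J)&&\text{by Proposition \ref{prop:graded}.}\qedhere
\end{align*}
\end{proof}

Together with Proposition \ref{prop:wedge}, this gives the inequality for Hopf subalgebras.

\begin{corollary}\label{cor:hopf}
Let $B,C$ be Hopf subalgebras of $A=\Bbbk\langle X\rangle$ which are finitely generated as algebras. Then
\[
\rr\big(A(B\cap C)^{+}\big)\leq\rr(AB^{+})\cdot\rr(AC^{+}).
\]
\end{corollary}

\begin{proof}
Any finite set of algebra generators of $B$ contained in $B^{+}$ generates the left ideal $AB^{+}$, and similarly for $C$. So Theorem \ref{thm:ideals} applies to $AB^{+}$ and $AC^{+}$, whose wedge is $A(B\cap C)^{+}$.
\end{proof}

We arrive at our main theorem. The subalgebras in it are not required to be homogeneous for the word length.

\begin{theorem}\label{thm:main}
Consider one of the following situations:
\begin{itemize}
\item[1)] $L$ is a free Lie algebra over any field, and $H,K$ are finitely generated subalgebras;
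\item[2)] $L$ is a free restricted Lie algebra over a field of characteristic $p>0$, and $H,K$ are finitely generated restricted subalgebras;
\item[3)] $L$ is a free color Lie superalgebra over a field of characteristic different from $2$ and $3$, and $H,K$ are finitely generated $G$-graded subalgebras.
\end{itemize}
Then $\rr(H\cap K)\leq\rr(H)\cdot\rr(K)$.
\end{theorem}

\begin{proof}
Since $H$ and $K$ involve only finitely many free generators of $L$, we may assume that $L$ is free on a finite set $X$. Let $U(-)$ denote the enveloping algebra, restricted in case 2). Then $U(L)=A=\Bbbk\langle X\rangle$.

In all three cases the Poincar\'e--Birkhoff--Witt theorem holds, and every subalgebra $S\subseteq L$ of the stated kind is free; see \cite{Shirshov,Witt} and \cite[Chapters 2 and 3]{BMPZ}. So $U(S)$ is a Hopf subalgebra of $A$, and $A$ is free as a right $U(S)$-module. If $Y$ is a free generating set of $S$, then $U(S)=\Bbbk\langle Y\rangle$. Hence $AU(S)^{+}\cong A\ot_{U(S)}U(S)^{+}$ is a free $A$-module on $Y$, that is,
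\begin{equation}\label{eq:ranks}
\rk(S)=\rk\big(AU(S)^{+}\big).
\end{equation}
Choose a homogeneous basis of $L$, with respect to $G$, which contains bases of $H\cap K$, $H$ and $K$. The associated Poincar\'e--Birkhoff--Witt basis shows that $U(H)\cap U(K)=U(H\cap K)$. The result now follows from \eqref{eq:ranks} and Corollary \ref{cor:hopf}.
\end{proof}

\begin{remark}
The proof does not assume that $H\cap K$ has finite rank. So Theorem \ref{thm:main} contains Kukin's theorem \cite{Kukin}.
\end{remark}

\subsection{Sharpness}
A free Lie algebra has no counterpart of the subgroups of finite index, which give equality in \eqref{eq:HN} for groups. Nevertheless, the product of the reduced ranks is the correct size.

\begin{proposition}\label{prop:sharp}
Let $L$ be the free Lie algebra on $x,y$ over any field, and let $a,b\geq1$. There are subalgebras $H,K\subseteq L$ with $\rr(H)=a$, $\rr(K)=b$ and $\rr(H\cap K)\geq ab-1$.
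\end{proposition}

\begin{proof}
Let $L_{i,j}$ be the component of $L$ of degree $i$ in $x$ and degree $j$ in $y$. By Lazard elimination \cite[Chapter 0]{Reutenauer}, the ideal generated by $y$ is free on the elements $(\ad x)^i(y)$, $i\geq0$. Let $H$ be generated by those with $i\leq a$. Then $H$ has rank $a+1$, and it contains $L_{i,j}$ whenever $i\leq a$ and $j\geq1$. Symmetrically, let $K$ be generated by the elements $(\ad y)^j(x)$, $0\leq j\leq b$.

The subalgebra $H\cap K$ lies in $L':=[L,L]$, and it contains $L_{i,j}$ for $1\leq i\leq a$ and $1\leq j\leq b$. The elements $(\ad x)^{i-1}(\ad y)^{j-1}([x,y])$, with $i,j\geq1$, form the usual basis of $L'/[L',L']$. Thus $H\cap K$ has an abelian quotient of dimension at least $ab$, and its rank is at least $ab$.
\end{proof}

\begin{remark}\label{rmk:equality}
In cases 2) and 3) of Theorem \ref{thm:main}, equality occurs with both reduced ranks greater than $1$. Let $X=\{x,y\}$, and let $J$ be a left ideal of finite codimension. For the pair $(D,A/J)$ the map $\partial$ is surjective, so Lemma \ref{lem:rank} gives $\rr(J)=\dim_{\Bbbk}A/J$.

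In case 2), let $q,q'$ be powers of $p$. In case 3), take $x,y$ odd and $q=q'=2$. Let $H$ and $K$ be the kernels of the maps
\[
L\to\Bbbk[x]/(x^{q}),\ y\mapsto0,\qquad\text{and}\qquad L\to\Bbbk[y]/(y^{q'}),\ x\mapsto0.
\]
The left ideals generated by $H$, $K$ and $H\cap K$ have codimensions $q$, $q'$ and $qq'$. By \eqref{eq:ranks}, these numbers are the three reduced ranks.
\end{remark}

For ordinary Lie algebras, our upper and lower bounds differ by $1$. \medskip

\noindent\textit{Question}: Can equality hold in case 1) of Theorem \ref{thm:main} when $H$ and $K$ both have rank at least $3$?

\section{Submultiplicativity in higher dimensions}\label{sec:groups}

Mineyev \cite{Mineyev} reformulated the strengthened form of \eqref{eq:HN} for groups as an inequality between dimensions of spaces of $\ell^2$-cycles of graphs, and he asked when the same inequality holds for complexes. He proved it for left-orderable groups under an analytic assumption, the deep-fall property, which he verified for graphs. Here we use the argument of Proposition \ref{prop:graded} to prove it for locally indicable groups, without any such assumption. We refer to \cite[Chapter 1]{Luck} for Hilbert modules and their dimension.

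Let $\Gamma$ be a countable group. By a \textit{$\Gamma$-complex} we mean a CW complex whose cells are permuted freely by $\Gamma$, with finitely many orbits. For such a complex $Y$, put
\[
a_i^{(2)}(Y):=\dim_{\Gamma}\mathrm{Ker}\big(\partial:\ell^2C_i(Y)\to\ell^2C_{i-1}(Y)\big).
\]

\begin{definition}[{cf.\ \cite{Mineyev}}]
A \textit{leafage} over a $\Gamma$-complex $\Sigma$ is a $\Gamma$-complex $Y=\bigsqcup_{s\in S}Y_s$, where $S$ is a countable $\Gamma$-set and the $Y_s$ are subcomplexes of $\Sigma$ with $\gamma Y_s=Y_{\gamma s}$ for all $\gamma\in\Gamma$.
\end{definition}

If $Y$ has $m$ orbits of cells, then each cell of $\Sigma$ lies in at most $m$ of the $Y_s$, because $\Gamma$ acts freely on the cells of $\Sigma$. It follows that, for a second leafage $Y'=\bigsqcup_{t\in T}Y'_t$, the fibre product
\[
Y\times_\Sigma Y'=\bigsqcup_{s,t}(Y_s\cap Y'_t)
\]
is again a leafage.

Recall that a group is \textit{locally indicable} if each of its nontrivial finitely generated subgroups maps onto $\mathbb{Z}$. This class is closed under extensions. By \cite{JL}, a countable locally indicable group $\Pi$ satisfies the strong Atiyah conjecture: the kernel of any map $\ell^2(\Pi)^n\to\ell^2(\Pi)^{n'}$ given by a matrix over $\mathbb{C}\Pi$ has integer dimension.

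\begin{theorem}\label{thm:leafages}
Let $\Gamma$ be a countable locally indicable group, and let $Y,Y'$ be leafages over a $\Gamma$-complex $\Sigma$. Then, for every $i\geq0$,
\[
a_i^{(2)}(Y\times_\Sigma Y')\leq a_i^{(2)}(Y)\cdot a_i^{(2)}(Y').
\]
\end{theorem}

\begin{proof}
Let $V_s$ and $W_t$ be the closed subspaces of $\ell^2C_i(\Sigma)$ formed by the cycles supported on $Y_s$ and on $Y'_t$, respectively. The spaces of $\ell^2$-cycles of $Y$, $Y'$ and $Y\times_\Sigma Y'$ are the Hilbert sums
\[
V:=\bigoplus_sV_s,\qquad W:=\bigoplus_tW_t,\qquad P:=\bigoplus_{s,t}(V_s\cap W_t).
\]

Let $m$ be as above, and let $\Lambda$ be the free abelian group on symbols $u_{s,l}$, for $s\in S$ and $1\leq l\leq m$. Then $\Pi:=\Lambda\rtimes\Gamma$ is countable and locally indicable. Let $\Omega$ be the compact dual group of $\Lambda$, with its Haar measure. We view the $u_{s,l}$ as its coordinate functions. A Hilbert $\Gamma$-module $E$ induces the Hilbert $\Pi$-module $\widetilde E:=L^2(\Omega,E)$, on which $\Lambda$ acts by multiplication and $\Gamma$ acts diagonally. Induction preserves dimension, so $\dim_\Pi\widetilde E=\dim_\Gamma E$.

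The generic functionals are the maps
\[
\mu_l:L^2(\Omega,\ell^2C_i(Y))\to L^2(\Omega,\ell^2C_i(\Sigma)),\qquad(v_s)_s\mapsto\sum_su_{s,l}\,v_s,
\]
for $1\leq l\leq m$. They are $\Pi$-equivariant, have norm at most $\sqrt m$, and are given by matrices over $\mathbb{Z}\Pi$. Almost everywhere on $\Omega$, all square submatrices of $(u_{s,l})$ are invertible. Since each cell of $\Sigma$ lies in at most $m$ of the $Y_s$, the maps $\mu_1,\dots,\mu_m$ have no common kernel.

For any set of indices, the common kernel of the corresponding $\mu_l$ inside $\widetilde V$ is the common kernel of these $\mu_l$ and of the boundary map. It is thus the kernel of a matrix over $\mathbb{Z}\Pi$, and its dimension is an integer. If this kernel is nonzero, some further $\mu_l$ does not vanish on it, and adding that index lowers the dimension by at least $1$. Hence there are $c\leq a_i^{(2)}(Y)$ indices such that $\mu:=(\mu_{l_1},\dots,\mu_{l_c})$ is injective on $\widetilde V$.

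Now take $v=(v_{s,t})\in\widetilde P$. For fixed $t$, the family $(v_{s,t})_s$ belongs to $\widetilde V$. Its image under $\mu$ lies in $L^2(\Omega,W_t)^c$, because $W_t$ is closed. Applying $\mu$ for each $t$ separately, we get a bounded, injective, $\Pi$-equivariant map $\widetilde P\to\widetilde W^{c}$. Therefore
\[
a_i^{(2)}(Y\times_\Sigma Y')=\dim_\Pi\widetilde P\leq c\,\dim_\Pi\widetilde W\leq a_i^{(2)}(Y)\cdot a_i^{(2)}(Y').\qedhere
\]
\end{proof}

\begin{remark}
When $\Gamma$ is free, $\Sigma$ is a tree and $i=1$, Theorem \ref{thm:leafages} is the form in which the strengthened Hanna Neumann conjecture is proven in \cite{Mineyev}.
\end{remark}

\end{document}
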